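\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\ssm}{\smallsetminus}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
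\DeclareMathOperator{\tr}{tr}

\title{A factorial Hurwitz bound for ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a smooth compact quotient $X$ of the unit ball in $\C^n$, or of any $n$-dimensional bounded symmetric domain, satisfies $|\Aut(X)| \le (Cn)^{5n} |e(X)|$, where $e$ is the Euler characteristic and $C$ is an absolute constant. Together with the example of a power of a Hurwitz curve, this shows that the Hurwitz constant for locally symmetric varieties has order $n^{\Theta(n)}$. The main case is that of nonarithmetic ball quotients. We show that a compact nonarithmetic complex hyperbolic $n$-orbifold has Euler characteristic at least $(13n)^{-5n}$ in absolute value. Earlier lower bounds were exponentially small in $n^2$.
\end{abstract}


\section{Introduction}\label{sec:intro}

Hurwitz proved that a compact quotient $C$ of the unit disc has at most $42|e(C)|$ automorphisms, where $e$ is the topological Euler characteristic. Stover \cite{Stover} studied the corresponding inequality for compact quotients of the ball $\B^2$ and found the sharp constant, $288$, for the arithmetic ones. He closed by pointing out how little is known about the problem in higher dimensions.

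The difficulty lies with nonarithmetic lattices. The covolume of an arithmetic lattice is controlled by Prasad's formula, which gives strong bounds in all dimensions \cite{BP, ES}. For a general cocompact lattice in $\PU(n,1)$, the available bounds, due to Adeboye and Wei \cite{AW} and Adeboye, Wang and Wei \cite{AWW}, come from a Zassenhaus neighborhood of the identity. This is a small ball in a group of dimension $n^2+2n$, so the resulting Hurwitz constants are at least exponential in $n^2$.

In this paper we bring the logarithm of the constant down to $O(n \log n)$, with no assumption of arithmeticity.

\begin{thm}\label{thm:Aut}
There is an absolute constant $C$ with the following property. If $X$ is a compact complex manifold of dimension $n$ whose universal cover is $\B^n$, or any other bounded symmetric domain, then
\[
|\Aut(X)| \le (Cn)^{5n}\, |e(X)|.
\]
\end{thm}

The $n^{th}$ power $X$ of a Hurwitz curve has $42^n\, n!\, |e(X)|$ automorphisms. Thus the optimal constant $b_n$ for the varieties in Theorem \ref{thm:Aut} satisfies
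\[
42^n\, n! \le b_n \le (Cn)^{5n},
\]
which determines $\log b_n$ up to a bounded factor. Theorem \ref{thm:Aut} follows from known results on arithmetic lattices together with the next theorem, which is our main result.

\begin{thm}\label{thm:Volume}
Let $n \ge 2$ and let $\mc{O} = \B^n / \Gam$, where $\Gam < \PU(n,1)$ is a cocompact nonarithmetic lattice, possibly with torsion. Then the orbifold Euler characteristic of $\mc{O}$ satisfies
\[
|e(\mc{O})| \ge \frac{n+1}{(13n)^{5n}}.
\]
Equivalently, $\mathrm{vol}(\mc{O}) \ge (4\pi)^n / \big(n!\,(13n)^{5n}\big)$ in the metric of holomorphic curvature $-1$.
\end{thm}

For ball quotients alone we expect that the Hurwitz constant is bounded independently of $n$, as it is in the arithmetic case. We do not prove this.

The proof of Theorem \ref{thm:Volume} makes no use of the Margulis lemma or of the structure of finite subgroups of $\Gam$. Write $\mc{O} = X/G$ with $X$ smooth and $G$ finite. Nonarithmeticity gives $X$ a second variation of Hodge structure, which $G$ preserves. Comparing it with the ball uniformization produces $G$-invariant rational functions of small degree, and B\'ezout's theorem then bounds the size of a $G$-orbit. There are three steps.

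\begin{enumerate}

\item In \S\ref{sec:Flat} and \S\ref{sec:Hodge}, we study a noncompact Galois conjugate of $\Gam$. We show that its Hodge bundle defines a generically \'etale map to a flag variety and has curvature bounded independently of $n$.

\item In \S\ref{sec:Function}, we build a bundle $Y \to X$ of total dimension $3n$ with a $G$-invariant rational vector field $\partial$ and a $G$-invariant rational function $s$. We prove that the values of $s, \partial s, \dots, \partial^{3n-1}s$ at a general point determine its image in $X$ up to finite ambiguity.

\item In \S\ref{sec:Degree}, we bound the poles of these functions and count. The gain comes from working on a variety of dimension $3n$ rather than on a frame bundle, whose dimension is quadratic in $n$.

\end{enumerate}

The Hodge theory of the Galois conjugates of a complex hyperbolic lattice was developed by Baldi and Ullmo \cite{BU}, building on \cite{Simpson, EG}. Hu and Zhang \cite{HZ} recently bounded the number of maximal complex totally geodesic submanifolds of a nonarithmetic ball quotient linearly in its volume. Our Lemma \ref{lem:Rank} is a form of the Ax--Schanuel theorem \cite{BT, BCFN}. The short proof we include uses the Lie algebra argument of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. The idea of separating points by the differential invariants of a geometric structure goes back to Cartan; see also \cite{Gromov}.


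\section{Automorphism groups and Euler characteristics}\label{sec:Aut}

Let $V = \C^{n+1}$ carry a hermitian form of signature $(n,1)$, and regard $\B^n$ as the set of negative lines in $V$. Let $L \subset V$ be the tautological line bundle on $\B^n$ and $\om$ its first Chern form, which is an invariant K\"ahler form. If $\Lam < \SU(n,1)$ is a torsion-free cocompact lattice, then $L$ descends to an ample line bundle on $X = \B^n/\Lam$. We use the same letter for a line bundle and its first Chern class. Hirzebruch proportionality gives
\begin{equation}\label{eq:Proportionality}
K_X = (n+1)L, \qquad |e(X)| = (n+1) L^n, \qquad \mathrm{vol}(X) = \frac{(4\pi)^n}{n!} L^n.
\end{equation}

For arithmetic lattices we need only the following known fact.

\begin{prop}\label{prop:Arithmetic}
There is an absolute constant $0 < c_0 \le 1/42$ such that $|e(\Om/\Gam)| \ge c_0$ for every bounded symmetric domain $\Om$ and every irreducible cocompact arithmetic lattice $\Gam < \Aut(\Om)^0$.
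\end{prop}

\begin{proof}
The lattice comes from an absolutely almost simple, simply connected group over a number field. Suppose this group has absolute rank at least two, and normalize Haar measures so that the compact real forms have volume one. By \cite[Thm.~A]{BP}, there are only finitely many choices of the field, the group, and the conjugacy class of an arithmetic lattice of covolume at most one. By \cite[\S 4.2]{BP}, $|e(\Om/\Gam)|$ is at least the covolume of the inverse image of $\Gam$ in the simply connected group. This gives a uniform bound.

If the absolute rank is one, then $\Om$ is a polydisc. In dimension one the bound is $1/42$, and D\v{z}ambi\'c \cite{Dzambic} found the minimum over all higher dimensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Aut}, assuming Theorem \ref{thm:Volume}]
Let $\Om$ be the universal cover of $X$. The lifts of the automorphisms of $X$ form a cocompact lattice $\Gam < \Aut(\Om)$ with $e(\Om/\Gam) = e(X)/|\Aut(X)|$. If $\Om$ has $m$ irreducible factors, then $\Aut(\Om)$ has at most $2^m m! \le 2^n n^m$ components. There is a decomposition $\Om = \prod \Om_i$ such that $\Gam \cap \Aut(\Om)^0$ has finite index in a product of irreducible lattices $\Gam_i < \Aut(\Om_i)^0$ \cite[Thm.~5.22]{Raghunathan}. Hence
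\[
\frac{|\Aut(X)|}{|e(X)|} \le 2^n n^m \prod_i |e(\Om_i/\Gam_i)|^{-1}.
\]

Put $n_i = \dim \Om_i$, and let $I$ be the set of $i$ for which $n_i \ge 2$ and $\Gam_i$ is nonarithmetic. For $i \in I$ the domain $\Om_i$ is a ball, by Margulis's arithmeticity theorem \cite{Margulis}. For $i \notin I$ we have $|e(\Om_i/\Gam_i)| \ge c_0$. Set $n' = \sum_{i \in I} n_i$, so that $m \le |I| + n - n'$. Since $n \cdot n_i^{5n_i} \le n_i \cdot n^{5n_i} \le 2^{n_i} n^{5n_i}$, Theorem \ref{thm:Volume} gives
\[
\frac{|\Aut(X)|}{|e(X)|} \le \Big(\frac{2}{c_0}\Big)^n n^{n-n'} \prod_{i \in I} n\,(13 n_i)^{5n_i} \le \Big(\frac{4 \cdot 13^5}{c_0}\Big)^n n^{5n}. \qedhere
\]
\end{proof}


\section{Subvarieties of flat bundles}\label{sec:Flat}

For the rest of the paper, $n \ge 2$ and $\Gam < \PU(n,1)$ is a cocompact nonarithmetic lattice. Let $\wt{\Gam}$ be its inverse image in $\SU(n,1)$. Choose a torsion-free normal subgroup $\Lam$ of finite index in $\wt{\Gam}$ and identify it with its image in $\Gam$. The finite group $G = \Gam/\Lam$ acts faithfully on the projective manifold $X = \B^n/\Lam$. By \eqref{eq:Proportionality}, Theorem \ref{thm:Volume} is the inequality
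\begin{equation}\label{eq:Goal}
|G| \le (13n)^{5n} L^n.
\end{equation}

Given a field automorphism $\sigma$ of $\C$, let $W$ be the representation of $\wt{\Gam}$ obtained from $V$ by applying $\sigma$ to matrix entries.

\begin{lem}\label{lem:Conjugate}
We can choose $\sigma$ so that $\Lam$ is unbounded in $\SL(W)$ and Zariski dense in $\PGL(V) \times \PGL(W)$.
\end{lem}

\begin{proof}
The numbers $\tr \Ad(\gamma)$, $\gamma \in \Lam$, are algebraic integers and generate a totally real number field $k$ \cite[Thm.~1.3.1]{BU}. Since $\Lam$ is nonarithmetic, the arithmeticity criterion \cite[Cor.~12.2.8]{DM} gives a nonidentity embedding of $k$ at which the $k$-form of $\PU(n,1)$ determined by $\Lam$ is noncompact. Extend this embedding to $\sigma$. By Borel density, $\Lam$ is Zariski dense in each of $\PGL(V)$ and $\PGL(W)$, and it is unbounded in the second.

If $\Lam$ were not dense in the product, its closure would be the graph of an isomorphism, by Goursat's lemma. An isomorphism preserves adjoint traces, so $\sigma$ would be the identity on $k$.
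\end{proof}

Fix such a $\sigma$. In this section, $H$ denotes either $\PGL(W)$ or $\PGL(V) \times \PGL(W)$, and $\mf{h}$ is its Lie algebra. Note that $\Lam$ injects into each simple factor of $H$. Consider the flat principal bundle
\[
P = (\B^n \times H)/\Lam \longrightarrow X,
\]
where $\gamma(z,h) = (\gamma z, \gamma h)$. The $\mf{h}$-valued form $\varpi = h^{-1}dh$ descends to $P$. The bundle $P$ is Zariski open in a projective variety, obtained by replacing each factor of $H$ by the projective space of matrices, and $\varpi$ is meromorphic there. Thus $P$ and $\varpi$ are algebraic.

Let $Z$ be a smooth irreducible quasiprojective variety with a morphism to $X$. We say that $Z$ is \emph{full} if the image of $\pi_1(Z)$ in $\Lam$ is Zariski dense in $H$, and \emph{vertical} if it maps to a point of $X$. A tangent vector is vertical if it maps to zero in $TX$.

Fullness is unchanged on passing to a dense Zariski open subset, since the inclusion is surjective on fundamental groups. If $Z$ dominates $X$, then the image of $\pi_1(Z)$ has finite index, so $Z$ is full. By a \emph{general fiber} of a rational map on $Z$ we mean an irreducible component of the fiber through a general point, taken in a sufficiently small dense open subset of $Z$.

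\begin{lem}\label{lem:Full}
Suppose that $Z$ is full.
\begin{enumerate}
\item A general fiber of any rational map on $Z$ is either vertical or full.
\item If $Z \to X$ factors through $P$ and the subspace $\mf{m} = \varpi(T_z Z)$ does not depend on $z \in Z$, then $\mf{m} = \mf{h}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After Stein factorization and shrinking, the map is a topological fiber bundle with smooth connected fiber $F$ \cite[Cor.~5.1]{Verdier}. The image of $\pi_1(F)$ is then normal in $\pi_1(Z)$, so its Zariski closure in $H$ is a normal subgroup.

If $\pi_1(F)$ has trivial image in $\Lam$, then $F \to X$ lifts to $\B^n$. Bounded holomorphic functions on $F$ are constant, so $F$ is vertical. Otherwise the image is nontrivial in each simple factor of $H$, and the normal subgroup is all of $H$.

(2) The map $h : \wt{Z} \to H$ on the universal cover has constant rank, and its local images are integral manifolds of the left-invariant distribution defined by $\mf{m}$. Hence $\mf{m}$ is the Lie algebra of a connected Lie subgroup $M$, and $h(\wt{Z})$ lies in a single coset $h_0 M$. By equivariance, the image of $\pi_1(Z)$ lies in $h_0 M h_0^{-1}$.

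This image is Zariski dense and normalizes $\Ad(h_0)\mf{m}$, so $\mf{m}$ is an ideal. Then $M$ is a product of simple factors of $H$ that contains a Zariski dense subgroup. Therefore $M = H$.
\end{proof}

\begin{lem}\label{lem:Rank}
Let $Z \to P$ be a morphism with $Z$ full. Suppose that at a general point of $Z$ the kernel of $\varpi$ contains a nonvertical vector. Then $\varpi : T_z Z \to \mf{h}$ is onto for general $z$.
\end{lem}

\begin{proof}
Take a counterexample $Z$ of least dimension. Shrink it so that $\varpi$ has constant rank and the hypothesis holds at every point. Then $\tau(z) = \varpi(T_z Z)$ is a morphism from $Z$ to a Grassmannian of subspaces of $\mf{h}$.

Locally, $h$ is a submersion onto a submanifold of $H$, and $\tau(z)$ is the left translate to the identity of the tangent space to that submanifold at $h(z)$. So $\tau$ factors locally through $h$, and $\ker \varpi \subset \ker d\tau$. A general fiber of $\tau$ is therefore tangent to $\ker \varpi$. It is not vertical, so it is full by Lemma \ref{lem:Full}(1), and it is again a counterexample. By minimality $\tau$ is constant, which contradicts Lemma \ref{lem:Full}(2).
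\end{proof}

\begin{cor}\label{cor:Rank}
Let $M$ be a projective homogeneous space of $H$, and let $S$ be an irreducible subvariety of $(\B^n \times M)/\Lam$ that dominates $X$. Then the locally defined projection $S \to M$ has rank $\min(\dim S, \dim M)$ at a general point.
\end{cor}

\begin{proof}
Write $M = H/H_0$ with $H_0$ parabolic, and let $Z \subset P$ be the inverse image of the smooth locus of $S$. It is an $H_0$-bundle over that locus, so it is irreducible. The rank of $\varpi$ on $Z$ exceeds the rank of $S \to M$ by $\dim H_0$. A nonzero tangent vector to $P$ killed by $\varpi$ is never vertical. By Lemma \ref{lem:Rank}, $\varpi$ is generically either injective or surjective on $TZ$.
\end{proof}

The next proposition allows us to separate points of $X$ using the derivatives of a single function.

\begin{prop}\label{prop:Derivatives}
Let $Z \subset P$ be a smooth irreducible locally closed subvariety that dominates $X$, and suppose that $\varpi : T_z Z \to \mf{h}$ is an isomorphism for all $z$. Let $\nu \in \mf{h}$ be nilpotent, and suppose that the vector field $\partial = \varpi^{-1}(\nu)$ on $Z$ is not everywhere vertical.

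Let $s$ be a nonconstant rational function on $Z$, and let $r$ be the largest integer such that $s, \partial s, \dots, \partial^{r-1}s$ are algebraically independent. Then a general fiber of $(s, \partial s, \dots, \partial^{r-1}s)$ is vertical.
\end{prop}

\begin{proof}
Shrink $Z$ so that the given map is a smooth morphism. Let $\tau(z) \subsetneq \mf{h}$ be the image under $\varpi$ of the tangent space to its fiber at $z$. The function $\partial^r s$ is algebraic over its predecessors. Hence the span of $ds, \dots, d(\partial^{r-1}s)$ is preserved by the Lie derivative along $\partial$, and the local flow $z \mapsto z_t$ of $\partial$ preserves the tangent spaces to the fibers. In the local coordinate $h$, this flow is right translation by $\exp(t\nu)$. It follows that
\begin{equation}\label{eq:Equivariance}
\tau(z_t) = \Ad(\exp(-t\nu))\, \tau(z).
\end{equation}

We show that $\tau$ is constant. Since $\nu$ is nilpotent, the formulas
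\[
(z,u) \longmapsto z \cdot \exp(u\nu) \in P, \qquad \tau^+(z,u) = \Ad(\exp(-u\nu))\,\tau(z)
\]
define morphisms on $Z \times \C$. Here the dot is the right action of $H$ on the fibers of $P$.

Consider the local flow $(z,u) \mapsto (z_t, u-t)$. Its generator is killed by the pullback of $\varpi$ and is generically nonvertical. By \eqref{eq:Equivariance}, it is tangent to the fibers of $\tau^+$. A general fiber $F$ of $\tau^+$ is therefore full, by Lemma \ref{lem:Full}(1), and Lemma \ref{lem:Rank} shows that $\varpi$ maps a general tangent space of $F$ onto $\mf{h}$. As this map has a nonzero kernel,
\[
\dim F \ge \dim H + 1 = \dim (Z \times \C).
\]
Thus $\tau^+$ is constant, and so is $\tau$.

Now Lemma \ref{lem:Full}(2) shows that a general fiber of $(s, \dots, \partial^{r-1}s)$ is not full. By Lemma \ref{lem:Full}(1), it is vertical.
\end{proof}


\section{The Hodge bundle of a Galois conjugate}\label{sec:Hodge}

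We also write $W$ for the flat holomorphic vector bundle on $X$ defined by the representation $W$. We have $H^1(\Lam, \mf{sl}(V)) = 0$ by local rigidity \cite{Weil}, and applying $\sigma$ gives $H^1(\Lam, \mf{sl}(W)) = 0$. Thus $W$ is an irreducible rigid local system. By \cite[Lem.~4.5]{Simpson}, it underlies a polarized complex variation of Hodge structure.

The Hodge filtration of an irreducible local system is unique up to renumbering \cite[Prop.~1.13]{Deligne}. Since $\wt{\Gam}$ normalizes $\Lam$ and acts on $W$, it follows that the filtration on $\B^n \times W$ is invariant under all of $\wt{\Gam}$.

Let $E \subset W$ be the smallest nonzero step of the Hodge filtration. It is a proper subbundle, since the monodromy is not unitary. Put $Q = W/E$ and identify $Q^*$ with the annihilator of $E$ in $W^*$. Let $p$ and $q$ be the ranks of $E$ and $Q$, so $p + q = n+1$. Let
\[
\theta : TX \longrightarrow \Hom(E,Q)
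\]
be the derivative of the map $z \mapsto E_z$.

All our projective bundles parametrize lines. Define
\[
Y_0 = \PP(E) \times_X \PP(Q^*), \qquad
\Fl = \{ ([w],[\vp]) \in \PP(W) \times \PP(W^*) : \vp(w) = 0 \}.
\]
Both have dimension $2n-1$. The variety $Y_0$ lies in the flat bundle over $X$ with fiber $\Fl$. Let $\delta$ be the locally defined projection from $Y_0$ to $\Fl$.

\begin{lem}\label{lem:Etale}
The map $\delta$ is a local isomorphism at a general point of $Y_0$. Moreover, $E$ is the only proper nonzero step of the Hodge filtration.
\end{lem}

\begin{proof}
The first assertion is Corollary \ref{cor:Rank}. It implies that the locally defined map $\PP(E) \to \PP(W)$ is a submersion at a general point $(z,[w])$. By Griffiths transversality, the image of its derivative lies in $E'_z/\C w$, where $E'$ is the next step of the filtration. Hence $E' = W$.
\end{proof}

For local systems of rank three, compare the second assertion with the work of Langer and Simpson \cite{LS}.

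Replacing $W$ by $W^*$ interchanges $E$ and $Q^*$ and preserves the conclusions of Lemma \ref{lem:Conjugate}. Since $p+q \ge 3$, we can and do assume that $q \ge 2$. Let $\mc{O}(-\zeta) \subset E$ and $\mc{O}(-\eta) \subset Q^*$ be the tautological line bundles on $Y_0$.

\begin{lem}\label{lem:Nef}
The bundles $E$ and $W^* \otimes L$ are nef on $X$. The classes $\zeta + L$ and $\eta + L$ are nef on $Y_0$, and
\[
(\zeta + \eta + 3L)^{2n-1} \le 24^n L^n.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:Etale}, the polarization is, up to sign, a hermitian form of signature $(p,q)$ on $W$ that is positive on each $E_z$. Move a given point of $\B^n$ to the origin and write $W = E_0 \oplus E_0^\perp$. Then $E_z$ is the graph of a linear map $f(z) : E_0 \to E_0^\perp$ of operator norm less than one, where $f$ is holomorphic and $f(0) = 0$. The Schwarz lemma gives
\[
\|\theta(v)\|_{\mathrm{op}} = \|df_0(v)\|_{\mathrm{op}} \le |v|.
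\]

In these coordinates, the Hodge metrics on $E$ and $Q^*$ are $|w|^2 - |f(z)w|^2$ and $|\vp|^2 - |\vp \circ f(z)|^2$, and the metric on $L$ is $1 - |z|^2$. At the origin, their curvatures in the direction $v$ are respectively
\[
|\theta(v)w|^2, \qquad |\vp \circ \theta(v)|^2, \qquad |v|^2.
\]
Thus the curvature forms of $E$ and $Q^*$, normalized as Chern forms and evaluated on unit vectors, lie between $0$ and $\om$. It follows that $E$, $Q^*$, $E^* \otimes L$ and $Q \otimes L$ are nef. Nefness of the last two means that $\zeta + L$ and $\eta + L$ are nef. The bundle $W^* \otimes L$ is an extension of $E^* \otimes L$ by $Q^* \otimes L$, so it is nef as well. See \cite[\S 6.2]{Lazarsfeld} for the basic properties of nef bundles.

The Chern form of $\zeta + \eta + 3L$ is the sum of the Fubini--Study forms on the fibers $\PP^{p-1} \times \PP^{q-1}$ and a horizontal form lying between $\om$ and $3\om$. Therefore
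\[
(\zeta + \eta + 3L)^{2n-1} \le \binom{2n-1}{n} \binom{n-1}{p-1} 3^n L^n \le 24^n L^n. \qedhere
\]
\end{proof}


\section{An invariant function}\label{sec:Function}

Let $\mc{K} \subset W$ be the bundle of rank $n$ on $Y_0$ whose fiber at $(z,[w],[\vp])$ is $\ker \vp$. Put
\[
\mc{E} = \big(\mc{O}(-\zeta) \oplus \mc{K}\big) \otimes \mc{O}(-\eta), \qquad Y = \PP(\mc{O}_{Y_0} \oplus \mc{E}).
\]
Then $Y$ is a projective manifold of dimension $3n$ containing the total space of $\mc{E}$ as an open subset. We write a general point of $Y$ as
\[
(z,\ w \otimes \vp,\ a \otimes \vp), \qquad w \in E_z, \quad \vp \in Q_z^*, \quad a \in \ker \vp.
\]
The center of $\wt{\Gam}$ acts trivially on $W \otimes W^*$, so $G$ acts on $Y$ compatibly with its action on $X$.

Where $\delta$ is a local isomorphism, the pair $(w \otimes \vp, a \otimes \vp)$ locally determines $z$. We can therefore define a local flow on $Y$ by
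\[
(w \otimes \vp,\ a \otimes \vp) \longmapsto \big((w + ta) \otimes \vp,\ a \otimes \vp\big),
\]
letting $z$ move so that the conditions $w + ta \in E_z$ and $\vp \in Q_z^*$ persist. Let $\partial$ be the generator of this flow, and let $\dot z \in T_z X$ be its projection.

The tensor $w \otimes \vp$ determines a covector $\psi \in T_z^* X$ by
\[
\psi(v) = \vp(\theta(v) w).
\]
Differentiating the condition $w + ta \in E_z$ gives
\begin{equation}\label{eq:Velocity}
\theta(\dot z) w = a \bmod E_z, \qquad \text{and hence} \qquad \psi(\dot z) = \vp(a) = 0.
\end{equation}

We now bring in the inclusion $\B^n \subset \PP(V)$. Let $\mathbf{z}$ be a local nonvanishing section of $L$, viewed as a $V$-valued function on $Y$. Under the identification $T_z X = \Hom(L_z, V/L_z)$, the vector $\dot z$ sends $\mathbf{z}$ to $\partial \mathbf{z}$. Let $\ddot z$ be the tangent vector that sends $\mathbf{z}$ to $\partial^2 \mathbf{z}$. Rescaling $\mathbf{z}$ changes $\ddot z$ by a multiple of $\dot z$. By \eqref{eq:Velocity}, the function
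\[
s = \psi(\ddot z)
\]
does not depend on the choice of $\mathbf{z}$. Everything used to define $\partial$ and $s$ is $\wt{\Gam}$-equivariant, so both are $G$-invariant.

Let $R$ be the pullback to $Y$ of the divisor of the Jacobian of $\delta$. Let $D_\infty = \PP(\mc{E})$ be the divisor at infinity, and let $D_0$ be the closure of the locus $w \otimes \vp = 0$. Set
\[
D = R + D_0 + D_\infty.
\]
This is a $G$-invariant effective divisor.

\begin{lem}\label{lem:Poles}
The vector field $\partial$ is rational. For every $j \ge 0$, the function $\partial^j s$ is rational with polar divisor at most $(2j+4)D$.
\end{lem}

\begin{proof}
Locally on $\PP(W^*)$, choose a representative $\vp$ and a basis of $\ker \vp$, both depending holomorphically on $[\vp]$. After reordering the basis, write
\[
w = u \cdot (1, y_2, \dots, y_n), \qquad a = (a_1, \dots, a_n).
\]
Then $([\vp], y)$ are coordinates on $\Fl$, and $(u,a)$ are linear coordinates on the fibers of $\mc{E}$. In these coordinates
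\[
\partial = a_1 \frac{\partial}{\partial u} + \sum_{i=2}^n \frac{a_i - a_1 y_i}{u}\, \frac{\partial}{\partial y_i}.
\]
The first term is a linear vector field, so it extends holomorphically across $D_\infty$. The coefficients in the sum are ratios of linear forms, with poles at most $D_0$. By Cramer's rule, the lift of $\partial/\partial y_i$ through $\delta$ has poles at most $R$.

Thus, if $b$ is a local equation for $D$, the vector field $b\,\partial$ is holomorphic. Consequently $\partial$ maps $\mc{O}_Y$ into $b^{-1}\mc{O}_Y$ and maps $b^{-i}\mc{O}_Y$ into $b^{-i-2}\mc{O}_Y$. So $\partial^2 \mathbf{z}$ has poles at most $3D$. The covector $\psi$ is linear in $u$ and has poles at most $D_\infty$. Hence $s$ has poles at most $4D$, and the lemma follows by induction on $j$.
\end{proof}

If we carried out this construction with $(V,L)$ in place of $(W,E)$, the flow lines would project to straight lines in $\PP(V)$ and $s$ would vanish. The next lemma is where we use that the two representations are different.

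\begin{lem}\label{lem:Nonconstant}
The function $s$ is not constant.
\end{lem}

\begin{proof}
Scalar multiplication on $\mc{E}$ preserves $\partial$ and rescales $\psi$. So $s$ is homogeneous of degree one, and it suffices to show that $s \neq 0$.

For $[\vp] \in \PP(W^*)$, let
\[
X_\vp = \{ z \in \B^n : \vp \in Q_z^* \}.
\]
These sets are the fibers of the locally defined projection $\PP(Q^*) \to \PP(W^*)$, which is generically a submersion by Lemma \ref{lem:Etale}. Fix a general point $(z,[\vp])$ of $\PP(Q^*)$. Near $z$, the set $X_\vp$ is a submanifold of $\PP(V)$ of dimension $q-1 \ge 1$. Its conormal space at $z$ consists of the covectors $\psi = \vp(\theta(\cdot)w)$ with $w \in E_z$. Let $\mathrm{II}$ be its projective second fundamental form. Flow lines of $\partial$ project into the sets $X_\vp$, so
\[
s = \psi\big(\mathrm{II}(\dot z, \dot z)\big).
\]
For general $w \in E_z$, the map $\delta$ identifies a neighborhood of $(z,[w])$ in $\PP(E)|_{X_\vp}$ with an open subset of $\PP(\ker \vp)$. Hence $\dot z$ runs through all of $T_z X_\vp$ as $a$ runs through $\ker \vp$.

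Suppose that $s = 0$. The quadratic form $\psi \circ \mathrm{II}$ then vanishes for general $w$, and so for all $w$. Thus $\mathrm{II} = 0$ at a general point of $\PP(Q^*)$. This means that the projective tangent space $T(z,\vp) \in \Gr(q,V)$ of $X_\vp$ is locally constant along $X_\vp$.

The space $T(z,\vp)$ is determined by $\ker(\vp \circ \theta)$, so the map
\[
(z,[\vp]) \longmapsto \big(z,\ T(z,\vp),\ [\vp]\big)
\]
is an algebraic embedding of a dense open subset of $\PP(Q^*)$ into the flat bundle with fiber $M = \Gr(q,V) \times \PP(W^*)$. Its image has dimension $n + q - 1 > n$, and $\dim M = pq + n > n$. However, the projection of the image to $M$ has rank $n$. This contradicts Corollary \ref{cor:Rank} for $H = \PGL(V) \times \PGL(W)$.
\end{proof}

\begin{prop}\label{prop:Separate}
There is an integer $r \le 3n$ such that the $G$-invariant morphism
\[
\Phi = (s, \partial s, \dots, \partial^{r-1}s) : Y \ssm D \longrightarrow \C^r
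\]
is dominant and its general fibers are vertical.
\end{prop}

\begin{proof}
Let $r \le \dim Y = 3n$ be the largest integer for which $\Phi$ is dominant. Choose a basis $w_0, w_1, \dots, w_n$ of $W$, and let $\vp_0$ be the last vector of the dual basis. Let $\nu$ send $w_0$ to $w_1$ and kill the other basis vectors. Since $n \ge 2$, the element $\exp(t\nu)$ fixes $\vp_0$ and $w_1$ and sends $w_0$ to $w_0 + t w_1$.

Take $H = \PGL(W)$ and consider
\[
Z = \{ (z,h) \in P : h w_0 \in E_z,\ h\vp_0 \in Q_z^* \}.
\]
This is a principal bundle over $Y_0$ for a parabolic subgroup of $H$. After removing the part over the Jacobian divisor of $\delta$, the form $\varpi$ is an isomorphism on each tangent space of $Z$. The morphism
\[
Z \longrightarrow Y, \qquad (z,h) \longmapsto (z,\ hw_0 \otimes h\vp_0,\ hw_1 \otimes h\vp_0)
\]
is dominant and carries the vector field $\varpi^{-1}(\nu)$ to $\partial$.

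Since $q \ge 2$, a general $a \in \ker \vp$ does not lie in $E_z$. By \eqref{eq:Velocity}, $\partial$ is generically nonvertical. Proposition \ref{prop:Derivatives} now applies to the pullback of $s$, which is nonconstant by Lemma \ref{lem:Nonconstant}. It shows that the kernel of $d\Phi$ is generically vertical on $Z$, and hence on $Y$.
\end{proof}


\section{Degree estimates}\label{sec:Degree}

It remains to bound the number of components of a general level set of $\Phi$. Let $\xi$ be the class of $\mc{O}(1)$ on the projective bundle $Y \to Y_0$, and put
\[
\alpha = \zeta + \eta + 2L, \qquad \beta = \xi + 2L, \qquad A = n\alpha + 2\beta.
\]

\begin{lem}\label{lem:Degree}
The classes $A$ and $A - D$ are nef, and $A$ is ample on each fiber of $Y \to X$. Furthermore,
\[
A^{3n} \le 384^n (n+2)^{2n-1} L^n.
\]
\end{lem}

\begin{proof}
The class $\alpha$ is nef by Lemma \ref{lem:Nef}. The bundle $\mc{E}^* \otimes L^{\otimes 2}$ is a quotient of two copies of $(W^* \otimes L) \otimes \mc{O}(\eta + L)$, which is nef by the same lemma. So $\beta$ is nef, and therefore so is $A$. Since $\alpha$ is ample on the fibers of $Y_0 \to X$, and $\beta$ is nef and ample on the fibers of $Y \to Y_0$, the class $A$ is ample on the fibers of $Y \to X$.

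Next we compute the class of $D$. We have $c_1(Q^*) = c_1(E)$, so
\[
K_{Y_0} = (n+1)L - 2c_1(E) - p\zeta - q\eta.
\]
The canonical bundle of $\Fl$ is $\mc{O}(-n,-n)$. Therefore
\[
R = (n+1)L - 2c_1(E) + (q-1)\zeta + (p-1)\eta.
\]
Also $D_\infty = \xi$ and $D_0 = \xi - \zeta - \eta$. Using $p + q = n+1$, we obtain
\[
A - D = (p+1)(\zeta + L) + (q+1)(\eta + L) + 2c_1(E),
\]
which is nef.

Finally, the rational Chern classes of the flat bundle $W$ vanish. The exact sequence
\[
0 \to \mc{K} \otimes \mc{O}(-\eta) \to W \otimes \mc{O}(-\eta) \to \mc{O}_{Y_0} \to 0
\]
then gives $c(\mc{O}_{Y_0} \oplus \mc{E}) = (1 - \zeta - \eta)(1-\eta)^{n+1}$. It follows that the pushforward of $\beta^{n+1+j}$ to $Y_0$ is the complete symmetric polynomial of degree $j$ in the $n+2$ classes
\[
\alpha,\ \eta + 2L,\ \dots,\ \eta + 2L.
\]
This polynomial has $\binom{n+1+j}{n+1}$ terms. Each of these classes is nef, and subtracting it from $\zeta + \eta + 3L$ leaves a nef class. By Lemma \ref{lem:Nef}, every monomial of degree $2n-1$ in them is at most $24^n L^n$. Since $\alpha^{2n} = 0$, we conclude that
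\begin{align*}
A^{3n} &\le 24^n L^n \sum_{i=0}^{2n-1} \binom{3n}{i} \binom{3n-i}{n+1} n^i\, 2^{3n-i} \\
&= 24^n L^n \binom{3n}{n+1} 2^{n+1} (n+2)^{2n-1}.
\end{align*}
The stated bound follows from $\binom{3n}{n+1} \le 2^{3n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Volume}]
Let $\Phi$ and $r$ be as in Proposition \ref{prop:Separate}, and choose a general point $(t_0, \dots, t_{r-1}) \in \C^r$. For $0 \le j \le r$, let $F_j$ be the closure in $Y$ of
\[
\{ y \in Y \ssm D : \partial^i s(y) = t_i \text{ for all } i < j \}.
\]
Then $F_0 = Y$, and $F_j$ is nonempty, $G$-invariant, and of pure codimension $j$.

By Lemma \ref{lem:Poles}, the function $\partial^j s - t_j$ defines a section of $\mc{O}_Y((2j+4)D)$. For $j < r$, this section vanishes on $F_{j+1}$ but not on any component of $F_j$. Since $A$ and $A - D$ are nef,
\[
A^{3n-j-1} \cdot F_{j+1} \le (2j+4)\, A^{3n-j-1} \cdot D \cdot F_j \le (2j+4)\, A^{3n-j} \cdot F_j.
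\]
Combining these inequalities and applying the inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:Bezout}
A^{3n-r} \cdot F_r \le A^{3n} \prod_{j=0}^{3n-1} (2j+4) \le (3n+3)^{3n} A^{3n}.
\end{equation}

By Proposition \ref{prop:Separate}, each component of $F_r$ lies in a fiber of $Y \to X$. The integral class $A$ is ample there, so each component contributes at least one to the left side of \eqref{eq:Bezout}. Since the $t_i$ are general, some component lies over a point of $X$ with trivial stabilizer in $G$. Its translates under $G$ are $|G|$ distinct components of $F_r$. By \eqref{eq:Bezout} and Lemma \ref{lem:Degree},
\[
|G| \le 384^n (3n+3)^{3n} (n+2)^{2n-1} L^n \le 10368^n (n+2)^{5n} L^n.
\]
Since $n + 2 \le 2n$ and $10368 \cdot 2^5 < 13^5$, this proves \eqref{eq:Goal}.
\end{proof}

\begin{rems}\
\begin{enumerate}

\item The commensurator of a nonarithmetic lattice is itself a lattice \cite{Margulis}. Theorem \ref{thm:Volume} therefore also bounds hidden symmetries: if $X$ is a compact nonarithmetic ball quotient of dimension $n \ge 2$, then $\pi_1(X)$ has index at most $(13n)^{5n}|e(X)|/(n+1)$ in its commensurator in $\PU(n,1)$.

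\item Only one Galois conjugate enters the proof. This is why the bound does not depend on the degree of the trace field or on the orders of torsion elements.

\item The exponent $5$ arises from differentiating $3n$ times, which contributes about $n^{3n}$, and from the Jacobian of $\delta$, which has degree about $n$ on a variety of dimension $2n-1$. We do not know whether $b_n = 42^n\, n!$ for every $n$.

\end{enumerate}
\end{rems}


\end{document}
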